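\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}

\title{Higher torsion orders and the coniveau of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
The generic hypersurface of degree $d$ and large dimension has a decomposition of the diagonal in codimension $c$ with rational coefficients. We prove that its least denominator is divisible by $(d!)^c$, with equality for $3\leq d\leq5$ and every $c$. We also prove that for almost all primes $p$, the exponent of $p$ in this denominator in degree $pD$ is the least $N$ such that smooth hypersurfaces of degree $D$ in $\PP^N$ have trivial rational Chow groups in dimensions $<c$. The generalized Bloch conjecture for hypersurfaces is thus equivalent to a statement about torsion.
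\end{abstract}

\section{Introduction}

In this paper, we study the denominators which occur in the generalized decomposition of the diagonal of a hypersurface. We bound them from below in all degrees and codimensions, and compute them in degree at most $5$ and large dimension. We then show that in higher degree they determine the exact range in which the rational Chow groups of hypersurfaces are trivial.

Let $X\subset\PP^N$ be a smooth complex hypersurface of degree $d\geq3$ and dimension $n=N-1\geq1$, let $h$ be the hyperplane class, and let $c\geq1$. By \cite{griffiths}, the spaces $H^{n-i,i}(X)_{prim}$ vanish for all $i<c$ exactly when $N\geq cd$. The generalized Bloch conjecture makes the following prediction.

\begin{conj}\label{conj} (cf. \cite{paranjape}, \cite{ELV}) If $N\geq cd$, then
\begin{equation}\label{trivial}
CH_i(X)_\Q=\Q h^{n-i}\quad\text{for all } i<c.
\end{equation}
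\end{conj}

This is known for $c=1$ by Roitman \cite{roitman}. Paranjape \cite{paranjape} proved (\ref{trivial}) for $N$ large, and explicit bounds were found by Esnault, Levine and Viehweg \cite{ELV} and by Otwinowska \cite{otwinowska}. For fixed $c$, these bounds grow like $d^c$. Voisin \cite{voisinhodgebloch} showed that the conjecture is equivalent to a strong form of the generalized Hodge conjecture for the very general $X$.

Property (\ref{trivial}) is governed by decompositions of the diagonal (cf. \cite{paranjape}, \cite{laterveer}), that is, by relations
\begin{equation}\label{decomp}
m\Delta_X=Z+\sum_{i=0}^n k_i\,h^i\times h^{n-i}\quad\text{in } CH_n(X\times X),
\end{equation}
where $m,k_i\in\Z$, and $Z$ is supported on $Y\times X$ for some closed subset $Y\subset X$ of codimension $\geq c$. We ask which integers $m$ can occur when no extension of the ground field is allowed. The basic case is that of the {\it generic} hypersurface, defined over the function field $K$ of the complex vector space $H^0(\PP^N,\mathcal{O}(d))$. The integers $m$ for which it satisfies a relation (\ref{decomp}) over $K$ form an ideal, and we denote by
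$$\tau_c(N,d)\geq0$$
its generator. This number kills $CH_i(X')/\Z h^{n-i}$ for $i<c$, for every smooth hypersurface $X'\subset\PP^N$ of degree $d$ over any extension of $\C$ (Lemma \ref{lemmachow}).

For $c=1$, this is the torsion order of the generic hypersurface, for which we have the following result of Roitman and of Chatzistamatiou and Levine.

\begin{theo} (\cite{roitman}, \cite{CL}) If $N\geq d$, then $\tau_1(N,d)$ divides $d!$ and is divisible by ${\rm lcm}(1,\ldots,d)$.
\end{theo}

Schreieder \cite{schreieder} proved related divisibility results for very general complex hypersurfaces, again for $c=1$. For $c\geq2$, we know of no lower bound in the literature other than the one inherited from $c=1$. Our first result is the following.

\begin{theo}\label{theoorder} Let $d\geq3$, $N\geq2$ and $c\geq1$.

(i) The integer $\tau_c(N,d)$ is divisible by $(d!)^c$.

(ii) If $N\geq\binom{2c+d}{d}$, the quotient $\tau_c(N,d)/(d!)^c$ is nonzero and has no prime factor greater than $d/3$.
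\end{theo}

\begin{coro}\label{corosmall} For $d=3,4,5$, any $c\geq1$ and $N\geq\binom{2c+d}{d}$, we have $\tau_c(N,d)=(d!)^c$.
\end{coro}

For $c=1$, statement (i) says that Roitman's bound is attained. For $c\geq2$, the usual construction with linear subspaces does not reach the value in Corollary \ref{corosmall}. On quartics, for example, it only gives multiples of $24^c\,2^{c(c-1)/2}$ (Remark \ref{remalinear}).

The main result of the paper describes what happens at the remaining primes $p\leq d/3$. We will see that $\tau_c(N+1,d)$ divides $\tau_c(N,d)$. Hence these numbers have a constant value $\tau_c(d)>0$ for $N$ large. We write $v_p$ for the $p$-adic valuation, with $v_p(0)=\infty$.

\begin{theo}\label{theomain} Let $p$ be a prime, and assume that $D=\lfloor d/p\rfloor$ is at least $3$. Then
$$v_p(\tau_c(d))=\min_{N\geq2}\,\bigl\{N+v_p(\tau_c(N,D))\bigr\}.$$
\end{theo}

The left hand side concerns hypersurfaces of very large dimension, where (\ref{trivial}) is known. The right hand side involves the dimensions in which (\ref{trivial}) first becomes true. Let $N_c(D)$ be the least $N\geq2$ such that (\ref{trivial}) holds for all smooth complex hypersurfaces of degree $D$ in $\PP^N$.

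\begin{coro}\label{coromain} Let $D\geq3$ and $c\geq1$.

(i) For every $N\geq N_c(D)$, property (\ref{trivial}) holds for all smooth complex hypersurfaces of degree $D$ in $\PP^N$.

(ii) We have $N_c(D)\leq v_p(\tau_c(pD))$ for every prime $p$, with equality for all but finitely many $p$.

(iii) Conjecture \ref{conj} holds for $c$ and for the degree $D$ if and only if there is a prime $p$ such that $p^{cD+1}$ does not divide $\tau_c(pD)$.
\end{coro}

For instance, all smooth quintics in $\PP^{10}$ have $CH_1\otimes\Q=\Q$ if and only if $p^{11}\nmid\tau_2(5p)$ for some prime $p$.

\begin{rema}{\rm We do not prove Conjecture \ref{conj}, and we do not determine $\tau_c(d)$ for all $c$ and $d$. Corollary \ref{coromain} shows that the second problem contains the first. In particular, the equality $\tau_c(d)=(d!)^c$ for all $c$ and $d$ would imply Conjecture \ref{conj}, and with it the prediction of the generalized Hodge conjecture that $H^n(X,\Q)_{prim}$ is supported in codimension $\lfloor N/d\rfloor$.}
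\end{rema}

In Section \ref{sec1}, we spread (\ref{decomp}) over the fibered self-product of the universal hypersurface, whose Chow groups are very simple. This technique is due to Voisin \cite{voisinhodgebloch}, \cite{voisincatanese}. Used with integral coefficients, it identifies $\tau_c(N,d)$ with the gcd of the coefficients of certain torus-equivariant classes, which are homogeneous polynomials of degree $N$. In Section \ref{sec2}, we show that $p$-locally these classes all come from equations of the form $g(x_1^p,\ldots,x_M^p)$. This is an elementary instance of equivariant localization (cf. \cite{brion}). The $p$-th power map multiplies a class of degree $N$ by $p^N$, which explains why a dimension appears as an exponent in Theorem \ref{theomain}. Section \ref{sec3} contains the application to Conjecture \ref{conj}.

\section{Decompositions of the diagonal and multidegrees\label{sec1}}

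The integer $c\geq1$ is fixed throughout. Subvarieties are closed and irreducible, and Chow groups have integral coefficients. We refer to \cite{EG}, \cite{brion} for equivariant Chow groups.

For $M\geq1$ and $d\geq0$, let $B_{M,d}$ be the space of complex polynomials
$$f=\sum_{1\leq|\alpha|\leq d}a_\alpha x^\alpha$$
in $x_1,\ldots,x_M$ with no constant term. Thus $B_{M,0}=0$. Put
$$\X_{M,d}=\{(x,f)\in\A^M\times B_{M,d},\ f(x)=0\},\qquad \sigma=\{0\}\times B_{M,d}\subset\X_{M,d}.$$
The torus $T=\mathbb{G}_m^M$ acts by $u\cdot(x,f)=(ux,f\circ u^{-1})$, leaving the function $f(x)$ invariant. We have
$$CH^*_T(\A^M\times B_{M,d})=\Z[t_1,\ldots,t_M],$$
where $t_i$ is the class of $\{x_i=0\}$. The class of $\{a_\alpha=0\}$ is $-\alpha\cdot t=-\sum_i\alpha_it_i$. The class of a $T$-invariant cycle $W$ of codimension $N$ in $\A^M\times B_{M,d}$ is a homogeneous polynomial $P_W$ of degree $N$, called its multidegree.

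We say that a subvariety $W\subset\X_{M,d}$ is {\it admissible} if it is $T$-invariant and if the general fiber of $W$ over its image in $B_{M,d}$ has dimension $\geq c$. This forces $M\geq c$. The codimension of $W$ is always taken in $\A^M\times B_{M,d}$. Let
$$e(N,d)\geq0$$
be the gcd of all the coefficients of all the polynomials $P_W$, where $M$ is arbitrary and $W\subset\X_{M,d}$ is admissible of codimension $N$.

\begin{lemm}\label{lemmabasic} Let $W\subset\X_{M,d}$ be admissible.

(i) If $a_\alpha$ does not vanish identically on $W$, every component of $W\cap\{a_\alpha=0\}$ is admissible.

(ii) If $d\geq1$, there are homogeneous polynomials $\lambda_W,\nu_W\in\Z[t]$ such that
\begin{equation}\label{eqclass}
[W]=\lambda_W[\sigma]+\nu_W[\X_{M,d}]\quad\text{in } CH_*^T(\X_{M,d}),
\end{equation}
and we have $P_W=\lambda_W\,t_1\cdots t_M$.

(iii) The integer $e(N+1,d)$ divides $e(N,d)$.
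\end{lemm}
{\bf Proof.} (i) A component $W'$ is invariant because $T$ is connected. Let $w\in W'$ be a general point. The fiber of $W\rightarrow B_{M,d}$ through $w$ has dimension $\geq c$ at $w$. It is contained in $W\cap\{a_\alpha=0\}$, hence in $W'$ near $w$.

(ii) The complement of $\sigma$ in $\X_{M,d}$ is an equivariant vector bundle over $\A^M\setminus\{0\}$. Its equivariant Chow group is therefore generated over $\Z[t]$ by the fundamental class, and the localization sequence gives (\ref{eqclass}). The multidegree of $\sigma$ is $t_1\cdots t_M$. That of $\X_{M,d}$ is $0$, since it is the divisor of an invariant function.

(iii) Introduce a new variable and consider
$$\{((x,0),f)\in\A^{M+1}\times B_{M+1,d},\ (x,f_{\mid x_{M+1}=0})\in W\}.$$
This subvariety is admissible, with multidegree $t_{M+1}P_W$.
\cqfd

Our goal in this section is the following comparison.

\begin{prop}\label{propcompare} Let $d\geq2$ and $N\geq2$. The generic hypersurface of degree $d$ in $\PP^N$ satisfies a relation (\ref{decomp}) with $m=e(N,d)$. If $d\geq3$, then $\tau_c(N,d)=e(N,d)$.
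\end{prop}

We first prove an affine version. Write $B=B_{N,d}$, $\X=\X_{N,d}$ and $b={\rm dim}\,B$.

\begin{lemm}\label{lemmaaffine} The group $CH_b(\X)$ is infinite cyclic, generated by $[\sigma]$. The $b$-dimensional subvarieties of $\X$ whose image in $B$ has codimension $\geq c$ generate the subgroup $\Z\,e(N,d)[\sigma]$.
\end{lemm}
{\bf Proof.} Write $f(x)=\sum_ix_iw_i$, where $w_i$ is the coefficient of $x_i$ in $f$ plus a polynomial in $x$ and in the $a_\alpha$ with $|\alpha|\geq2$. Taking the $w_i$ as new coordinates identifies $\X$ with the product of an affine space and the affine cone over a smooth quadric $Q$ of dimension $2N-2$. Hence
$$CH_b(\X)\cong CH_{N-1}(Q)/h\cdot CH_N(Q)\cong\Z,$$
and a generator is given by the linear space $\{x=0\}$, that is, by $\sigma$.

Denote by $R\subset CH_b(\X)$ the subgroup generated by the subvarieties in the statement. Let $W$ be one of them, and let $H$ be the closure of its image in $B$. For a one-parameter subgroup $\gamma$ of $T$, the closure of $\{(\gamma(u)w,u),\ w\in W,\ u\neq0\}$ in $\X\times\A^1$ gives a rational equivalence between $W$ and a limit cycle, which is $\gamma$-invariant. This cycle lies over the limit of $H$, which still has codimension $\geq c$. We apply this to the $N$ factors of $T$ in turn (cf. \cite{hirschowitz}). Invariance under the previous factors is preserved at each step, so $W$ is rationally equivalent to a sum of admissible subvarieties $W_j$ of codimension $N$. In (\ref{eqclass}), $\lambda_{W_j}$ is then an integer divisible by $e(N,d)$, and $\nu_{W_j}$ has degree $N-1>0$. Forgetting the action gives $[W_j]=\lambda_{W_j}[\sigma]$. Thus $R\subset\Z\,e(N,d)[\sigma]$.

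Conversely, let $W\subset\X_{M,d}$ be admissible of codimension $N$, with $M$ arbitrary. Let $k\neq0$ be the coefficient in $P_W$ of a monomial $t_1^{n_1}\cdots t_M^{n_M}$. We have to show that $k[\sigma]\in R$. We have $\sum_in_i=N$, and all $n_i\geq1$ by Lemma \ref{lemmabasic}(ii). Choose a decomposition $\A^N=\bigoplus_iV_i$ with ${\rm dim}\,V_i=n_i$, and put
$$\widehat S=\prod_i(V_i\setminus\{0\}),\qquad S=\prod_i\PP(V_i).$$
Consider the map
$$\rho:\widehat S\times\A^M\times B\rightarrow\A^M\times B_{M,d},\qquad (v,x,f)\mapsto(x,f_v),$$
where $f_v(y)=f(\sum_iy_iv_i)$. It is smooth, because the $v_i$ are independent, so that $f\mapsto f_v$ is linear and surjective. It is equivariant for the free action $u\cdot(v,x,f)=(u^{-1}v,ux,f)$ of $\mathbb{G}_m^M$. The quotient of its source is $L\times B$, where $L\rightarrow S$ is the total space of $\bigoplus_i\mathcal{O}_{\PP(V_i)}(-1)$. The natural map
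$$\pi:L\times B\rightarrow\A^N\times B$$
is proper, and the quotient of $\rho^{-1}(\X_{M,d})$ is the divisor $\widetilde\X=\pi^{-1}(\X)$.

Let $\widetilde W\subset\widetilde\X$ be the quotient of $\rho^{-1}(W)$. It has dimension $b$. Pulling back (\ref{eqclass}) gives
$$[\widetilde W]=\lambda_W(\xi)\cap[S\times B]+\nu_W(\xi)\cap[\widetilde\X]\quad\text{in } CH_b(\widetilde\X),$$
where $\xi_i=c_1(\mathcal{O}_{\PP(V_i)}(-1))$. The push-forward of the first term to $\X$ is $\pm k[\sigma]$, since $k$ is the coefficient of $\prod_it_i^{n_i-1}$ in $\lambda_W$. By the projection formula, the push-forward of the second term is the intersection of the divisor $\X$ with $z\times B$, where $z\in CH_1(\A^N)$ is the image of $\nu_W(\xi)\cap[L]$. As $N\geq2$, we have $z=0$. Hence $\pi_*[\widetilde W]=\pm k[\sigma]$.

Finally, the fibers of $\widetilde W\rightarrow S\times B$ have dimension $\geq c$ at every point, and $\pi$ embeds each of them in a fiber of $\X\rightarrow B$. So $\pi_*[\widetilde W]\in R$.
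\cqfd

{\bf Proof of Proposition \ref{propcompare}.} Let $\mathcal{B}=H^0(\PP^N,\mathcal{O}(d))$, let $\mathcal{U}\subset\PP^N\times\mathcal{B}$ be the universal hypersurface, and let
$$\Y=\mathcal{U}\times_{\mathcal{B}}\mathcal{U}=\{(y,z,F),\ F(y)=F(z)=0\}.$$
The relative diagonal $\Delta\subset\Y$ has dimension $q=N+b$. Its complement is a vector bundle over the complement of the diagonal in $\PP^N\times\PP^N$. Therefore
\begin{equation}\label{eqgen}
CH_q(\Y)\ \text{is generated by }\Delta\text{ and the classes } h^i\times h^{n-i}.
\end{equation}

The open subset of $\Y$ where $y$ and $z$ lie in $\A^N$ is isomorphic to $\A^N\times\X$, by
$$(y,z,F)\mapsto(y,\,z-y,\,F(y+\cdot)).$$
Restriction to this open subset defines a homomorphism
$$\iota:CH_q(\Y)\rightarrow CH_q(\A^N\times\X)\cong CH_b(\X)=\Z.$$
It sends $\Delta$ to $1$ and, as $n\geq1$, it sends each $h^i\times h^{n-i}$ to $0$. By (\ref{eqgen}), every $\mathcal{Z}\in CH_q(\Y)$ satisfies
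\begin{equation}\label{eqiota}
\mathcal{Z}\equiv\iota(\mathcal{Z})\Delta\quad\text{modulo the classes } h^i\times h^{n-i}.
\end{equation}

Let $\mathcal{R}\subset CH_q(\Y)$ be generated by the subvarieties whose image under the first projection to $\mathcal{U}$ has codimension $\geq c$. The restriction of such a subvariety to $\{y\}\times\X$, for general $y\in\A^N$, lies over a subset of codimension $\geq c$ of $B$. In the other direction, if $W$ is one of the subvarieties in Lemma \ref{lemmaaffine}, the closure of $\A^N\times W$ belongs to $\mathcal{R}$. Lemma \ref{lemmaaffine} thus gives
$$\iota(\mathcal{R})=e(N,d)\,\Z.$$
Choosing $\mathcal{Z}\in\mathcal{R}$ with $\iota(\mathcal{Z})=e(N,d)$ and restricting (\ref{eqiota}) to the generic fiber proves the first statement.

Now assume that the generic hypersurface $X$ satisfies (\ref{decomp}). The closure $\mathcal{Z}$ of $Z$ in $\Y$ belongs to $\mathcal{R}$. By (\ref{eqiota}), the cycle $(m-\iota(\mathcal{Z}))\Delta_X$ is a combination of the $h^i\times h^{n-i}$, so it acts as $0$ on the primitive cohomology of the geometric generic fiber. For $d\geq3$ this cohomology is nonzero. Hence $m=\iota(\mathcal{Z})$, which is divisible by $e(N,d)$.
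\cqfd

The only input from Hodge theory is the following consequence.

\begin{coro}\label{corohodge} For all $d\geq0$ and $N<cd$, we have $e(N,d)=0$.
\end{coro}
{\bf Proof.} There is nothing to prove for $d=0$. For $d\geq1$, an admissible $W$ of codimension $N$ with $P_W\neq0$ satisfies $N\geq M\geq c$, by Lemma \ref{lemmabasic}(ii). This settles $d=1$. It also settles $c=1$, $d=2$: if $N=M=1$, then $W$ must be $\A^1\times\{0\}$, which has codimension $2$.

In the remaining cases we may assume $N=cd-1\geq2$, by Lemma \ref{lemmabasic}(iii). Choose an isomorphism $\overline K\cong\C$ and view the generic hypersurface as a complex variety $X$. If $e(N,d)\neq0$, we have a relation (\ref{decomp}) with $m\neq0$. Letting it act on cohomology, we find that $H^n(X,\Q)_{prim}$ is supported on $Y$, so that $H^{n-c+1,c-1}(X)_{prim}=0$. But by \cite{griffiths}, this space is the piece of degree $cd-N-1=0$ of the Jacobian ring of $X$, which has dimension $1$.
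\cqfd

\section{Proof of Theorems \ref{theoorder} and \ref{theomain}\label{sec2}}

Let $e(d)$ be the gcd of the $e(N,d)$ for all $N$. It is nonzero, because $\A^c\times\{0\}\subset\X_{c,d}$ is admissible with multidegree $\prod_\alpha(-\alpha\cdot t)$. By Lemma \ref{lemmabasic}(iii), $e(N,d)=e(d)$ for $N$ large.

Fix a prime $p$ and put $D=\lfloor d/p\rfloor$. For $P\in\Z[t]$, let $v_p(P)$ be the least valuation of a coefficient of $P$. By Gauss's lemma,
\begin{equation}\label{eqgauss}
v_p\bigl((\alpha\cdot t)P\bigr)=v_p(P)\quad\text{if }\alpha\notin p\Z^M.
\end{equation}
The subspace $B'\subset B_{M,d}$ defined by $a_\alpha=0$ for all $\alpha\notin p\Z^M$ consists of the polynomials $f=g(x_1^p,\ldots,x_M^p)$ with $g\in B_{M,D}$. Consider the finite flat map
$$\varphi:\A^M\times B'\rightarrow\A^M\times B_{M,D},\qquad(x,f)\mapsto((x_1^p,\ldots,x_M^p),g).$$

\begin{lemm}\label{lemmapower} Let $V\subset\X_{M,D}$ be admissible of codimension $s$. Then $\varphi^*V$, viewed as a cycle on $\A^M\times B_{M,d}$, is a sum of admissible subvarieties of codimension $s+{\rm dim}\,B_{M,d}-{\rm dim}\,B_{M,D}$, and
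$$v_p(P_{\varphi^*V})=s+v_p(P_V).$$
\end{lemm}
{\bf Proof.} The map $\varphi$ is equivariant with respect to the endomorphism $u\mapsto u^p$ of $T$. Hence the components of $\varphi^{-1}(V)$ are invariant. They lie in $\X_{M,d}$ and map finitely onto $V$, so they are admissible. The $p$-th power map of $T$ sends $t_i$ to $pt_i$, so the class of $\varphi^*V$ in $\A^M\times B'$ is $P_V(pt)=p^sP_V(t)$. Therefore
$$P_{\varphi^*V}=p^s\,P_V\prod_{|\alpha|\leq d,\ \alpha\notin p\Z^M}(-\alpha\cdot t),$$
and we conclude by (\ref{eqgauss}).
\cqfd

The key point is that no other admissible subvariety has a smaller valuation.

\begin{prop}\label{propkey} For all $d\geq0$, we have
$$v_p(e(d))=\min_{N\geq0}\,\bigl\{N+v_p(e(N,D))\bigr\}.$$
\end{prop}
{\bf Proof.} Let $\kappa$ be the right hand side. Lemma \ref{lemmapower} gives $v_p(e(d))\leq\kappa$. We prove that $v_p(P_W)\geq\kappa$ for every admissible $W\subset\X_{M,d}$, by induction on $M$ and, for fixed $M$, on ${\rm dim}\,W$. There are three cases.

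\smallskip
1) {\it Some $x_i$ vanishes identically on $W$.} Say $i=M$. Then $M\geq2$, and $P_W$ is $t_M$ times the class of $W$ in $\A^{M-1}\times B_{M,d}$. We now remove, one at a time, the coordinates $a_\alpha$ with $\alpha_M>0$.

Let $E$ be the current ambient space, let $E'=\{a_\alpha=0\}\subset E$, and let $V\subset E$ be admissible. If $V\subset E'$, the class of $V$ in $E$ is $-\alpha\cdot t$ times its class in $E'$. Otherwise, the class of $V$ in $E$ equals the class in $E'$ of the intersection cycle $V\cdot E'$, whose components are admissible by Lemma \ref{lemmabasic}(i).

At the end of this process, $P_W$ is expressed as a $\Z[t]$-linear combination of multidegrees of admissible subvarieties of $\X_{M-1,d}$. The induction hypothesis on $M$ applies.

\smallskip
2) {\it Some $a_\alpha$ with $\alpha\notin p\Z^M$ does not vanish identically on $W$.} Let $\sum_jm_jW_j$ be the divisor of $a_\alpha$ on $W$, which may be zero. Then
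$$(-\alpha\cdot t)\,P_W=\sum_jm_jP_{W_j}.$$
The $W_j$ are admissible and have smaller dimension, so the right hand side has valuation $\geq\kappa$. By (\ref{eqgauss}), so does $P_W$.

\smallskip
3) {\it Neither of the above holds.} Then $W\subset\A^M\times B'$, and $W$ meets the open set where all $x_i\neq0$. The subgroup $\mu_p^M\subset T$ acts trivially on $B'$, and $\varphi$ is the quotient map by this subgroup. As $W$ is $T$-invariant, we have $W=\varphi^{-1}(V)$ as sets, where $V=\varphi(W)$. Since $\varphi$ is \'etale at the generic point of $W$, we even have $W=\varphi^*V$ as cycles. The subvariety $V\subset\X_{M,D}$ is admissible. If $s$ is its codimension, Lemma \ref{lemmapower} gives
$$v_p(P_W)=s+v_p(P_V)\geq s+v_p(e(s,D))\geq\kappa.$$
\cqfd

{\bf Proof of Theorem \ref{theomain}.} For $D\geq3$, the terms with $N\leq1$ in Proposition \ref{propkey} are infinite by Corollary \ref{corohodge}. Proposition \ref{propcompare} allows us to replace $e$ by $\tau_c$ in the other terms and on the left hand side.
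\cqfd

For the upper bounds, we start from linear subspaces. Let $\mathcal{S}$ and $\mathcal{Q}$ be the tautological subbundle and quotient bundle on the Grassmannian $G(c,N)$ of $c$-dimensional vector subspaces of $\A^N$. Put $\mathcal{E}_D=\bigoplus_{j=2}^D{\rm Sym}^j\mathcal{S}^*$, and let $r$ be its rank.

\begin{lemm}\label{lemmalinear} Let $D\geq1$, and let $\Sigma\subset G(c,N)$ be a Schubert variety of dimension $r$ for the coordinate flag. There is a cycle on $\X_{N,D}$ which is zero or a multiple of an admissible subvariety of codimension $N$, and whose multidegree is
$$\pm\,t_1\cdots t_N\int_\Sigma c_r(\mathcal{E}_D).$$
\end{lemm}
{\bf Proof.} The variety
$$I=\{(\Lambda,x,f)\in\Sigma\times\A^N\times B_{N,D},\ x\in\Lambda,\ f_{\mid\Lambda}=0\}$$
is an invariant subbundle of the trivial bundle over $\Sigma$, with quotient $\mathcal{Q}\oplus\mathcal{S}^*\oplus\mathcal{E}_D$. Its class is the equivariant top Chern class of this quotient, which is $\pm t_1\cdots t_N\,c_r(\mathcal{E}_D)$. We push $[I]$ forward to $\A^N\times B_{N,D}$. The image of $I$ is a union of subsets $\Lambda\times\{f\}$, so it is admissible.
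\cqfd

{\bf Proof of Theorem \ref{theoorder}.} (i) We show that $v_p(e(d))\geq c\,v_p(d!)$ by induction on $d$, the case $d=0$ being trivial. By Corollary \ref{corohodge}, only the terms with $N\geq cD$ contribute to the minimum in Proposition \ref{propkey}. Hence
$$v_p(e(d))\geq cD+v_p(e(D))\geq c\,\bigl(D+v_p(D!)\bigr)=c\,v_p(d!).$$
As $e(d)$ divides $e(N,d)=\tau_c(N,d)$, this proves (i).

(ii) Let $p>d/3$, so that $D\leq2$. We claim that for some $M\leq2c$ there is an admissible $V\subset\X_{M,D}$ of codimension $cD$ with $v_p(P_V)\leq c\,v_p(D!)$. For $D=0$ or $1$, take $M=c$ and $V=\A^c\times\{0\}$, whose multidegree is $1$ or $\pm t_1\cdots t_c$. For $D=2$, take $M=2c$. If $\xi_1,\ldots,\xi_c$ are the Chern roots of $\mathcal{S}^*$, then
$$c_r({\rm Sym}^2\mathcal{S}^*)=2^c\prod_i\xi_i\prod_{i<j}(\xi_i+\xi_j).$$
This is $2^c$ times the Schubert class of the partition $(c,c-1,\ldots,1)$, which fits in a $c\times c$ square. Lemma \ref{lemmalinear}, applied to the dual Schubert variety in $G(c,2c)$, gives the claim.

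In all three cases we have $cD\leq{\rm dim}\,B_{M,D}$. By Lemma \ref{lemmapower}, the cycle $\varphi^*V$ has codimension at most ${\rm dim}\,B_{M,d}<\binom{2c+d}{d}$, and
$$v_p(P_{\varphi^*V})\leq cD+c\,v_p(D!)=c\,v_p(d!).$$
Lemma \ref{lemmabasic}(iii) now gives $v_p(e(N,d))\leq c\,v_p(d!)$ for $N\geq\binom{2c+d}{d}$.
\cqfd

Corollary \ref{corosmall} follows, since there is no prime $\leq5/3$. For $c=2$, we can go two degrees further.

\begin{coro} We have $\tau_2(d)=(d!)^2$ for $3\leq d\leq7$.
\end{coro}
{\bf Proof.} It remains to treat $d=6,7$ and $p=2$, where $D=3$. On $G(2,6)$, with $c_i=c_i(\mathcal{S}^*)$, we have
$$c_7(\mathcal{E}_3)=36\,c_1c_2^2(2c_1^2+c_2),\qquad\int c_1^4c_2^2=2,\qquad\int c_1^2c_2^3=1.$$
The degree of $c_7(\mathcal{E}_3)$ on the Schubert divisor is thus $180$, and $e(6,3)$ divides $180$ by Lemma \ref{lemmalinear}. Proposition \ref{propkey} gives $v_2(e(d))\leq6+2=2\,v_2(d!)$.
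\cqfd

\begin{rema}\label{remalinear}{\rm The class $c_r(\mathcal{E}_d)=\prod_{2\leq|\alpha|\leq d}(\alpha\cdot\xi)$ is divisible by $\prod_\alpha\gcd(\alpha_1,\ldots,\alpha_c)$. For $d=4$ this number is $24^c\,2^{c(c-1)/2}$. So Lemma \ref{lemmalinear} applied directly to quartics is not optimal when $c\geq2$. The subvarieties which give the correct power of $2$ are the inverse images, under the squaring map, of linear spaces contained in quadrics.}
\end{rema}

\section{On the rational Chow groups of hypersurfaces\label{sec3}}

It remains to relate the integers $\tau_c(N,d)$ to Chow groups. The argument is the usual one (cf. \cite[Chapter 3]{voisinbook}).

\begin{lemm}\label{lemmachow} Let $d\geq3$ and $N\geq2$.

(i) Let $X'\subset\PP^N$ be a smooth hypersurface of degree $d$ over a field $k\supset\C$. Then $X'$ satisfies a relation (\ref{decomp}) with $m=\tau_c(N,d)$, and this integer kills $CH_i(X')/\Z h^{n-i}$ for $i<c$.

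(ii) We have $\tau_c(N,d)\neq0$ if and only if (\ref{trivial}) holds for all smooth complex hypersurfaces of degree $d$ in $\PP^N$.
\end{lemm}
{\bf Proof.} (i) Extend the generic relation from $K=\C(\mathcal{B})$ to $k(\mathcal{B})$, and specialize the coefficients of the equation one at a time to those of $X'$ (see \cite[20.3]{fulton}). Each step is a specialization over a discrete valuation ring, so $Y$ specializes to a subset of codimension $\geq c$. This gives (\ref{decomp}) for $X'$.

Let $z\in CH_i(X')$ with $i<c$. By Chow's moving lemma, $z$ has a representative disjoint from $Y$, so that $Z_*z=0$. Hence $mz=k_i\,{\rm deg}(z)\,h^{n-i}$.

(ii) One implication follows from (i). For the other, let $X$ be the generic hypersurface. As $\overline K\cong\C$, the variety $X_{\overline K}$ satisfies (\ref{trivial}). By \cite{paranjape}, \cite{laterveer}, there is then a relation
$$m\Delta=Z+\sum_{i<c}Z_i\times h^{n-i},\qquad m\neq0,$$
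over a finite extension $K'$ of $K$. Here the $Z_i$ have codimension $i$, and $Z$ is supported on $Y\times X_{K'}$ with ${\rm codim}\,Y\geq c$. The push-forward $Z'$ of $Z$ to $X\times X$ satisfies the same support condition, and acts on primitive cohomology as multiplication by $m[K':K]$. By (\ref{eqgen}), we have $Z'\equiv m'\Delta_X$ modulo the $h^i\times h^{n-i}$, for some integer $m'$. Comparing the actions on primitive cohomology gives $m'=m[K':K]\neq0$, so $\tau_c(N,d)\neq0$.
\cqfd

{\bf Proof of Corollary \ref{coromain}.} By Lemma \ref{lemmachow}(ii), $N_c(D)$ is the least $N$ for which $\tau_c(N,D)\neq0$. Since $\tau_c(N+1,D)$ divides $\tau_c(N,D)$, statement (i) follows.

Theorem \ref{theomain} with $d=pD$ now reads
$$v_p(\tau_c(pD))=\min_{N\geq N_c(D)}\,\bigl\{N+v_p(\tau_c(N,D))\bigr\}.$$
The right hand side is at least $N_c(D)$. Equality holds exactly when $p$ does not divide the nonzero integer $\tau_c(N_c(D),D)$. This proves (ii).

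Finally, $N_c(D)\geq cD$ by Corollary \ref{corohodge}. By (i), Conjecture \ref{conj} for $c$ and $D$ is therefore the equality $N_c(D)=cD$. By (ii), this holds if and only if $v_p(\tau_c(pD))\leq cD$ for some prime $p$.
\cqfd

\end{document}
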